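\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Recovery of non-compactly supported metrics and potentials]{Recovery of an asymptotically Euclidean manifold and of non-compactly supported electromagnetic potentials from the scattering matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, in dimension $n\ge3$, the scattering matrix at high energies determines a Riemannian manifold with a short range Euclidean end, together with a magnetic and an electric potential, up to isometry and gauge. The coefficients are not assumed to be known near infinity, and there is no condition on topology, trapping, conjugate points or size. The same holds for Melrose's scattering manifolds, under a condition on the boundary metric which excludes only countably many multiples of any given metric. The main step is a lens rigidity theorem at infinity, obtained from a weighted estimate for the ray transform and a nonlinear iteration.

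\medskip\noindent
{\bf Keywords:} Inverse scattering, electromagnetic potential, unbounded domain, asymptotically Euclidean manifold, lens rigidity.

\medskip\noindent
{\bf Mathematics subject classification 2020:} 35R30, 58J50, 53C65.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Statement of the problem}
Let $(Y,h)$ be a closed Riemannian manifold of dimension $d=n-1\ge2$. Let $M$ be a connected manifold which is the union of a compact set and of an end $(R_0,\infty)\times Y$, with variables $(r,y)$. Put $g_c=dr^2+r^2h$. A smooth tensor field belongs to $S^{-m}$ if its components in the coframe $(dr,r\,dy)$, and all their derivatives with respect to $r\partial_r$ and $\partial_y$, are $O(r^{-m})$. We write $S^{-\infty}=\bigcap_mS^{-m}$.

Given a metric $g$, a real $1$-form $A$ and a real function $q$, all smooth on $M$, we consider
\[H=(d+iA)^*(d+iA)+q.\]
We work in two settings.
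\begin{itemize}
\item $(M,g,A,q)$ is \emph{short range} if $Y$ is the unit sphere, so that the end is the exterior of a ball in $\R^n$, and $g-g_c,\,A,\,q\in S^{-1-\rho}$ for some $\rho>0$.
\item $(M,g,A,q)$ is \emph{of scattering type} over $(Y,h)$ if, on the end, $g=dr^2+r^2h_r$ with $h_\infty=h$, and if $h_r$, $r^2q$ and the components of $r^2A$ are smooth in $(1/r,y)$ up to $1/r=0$. Every scattering metric in the sense of Melrose \cite{Me1} has this form, see \cite{JS}.
\end{itemize}
We write $u\sim(b_-,b_+)$, with $b_\pm\in L^2(Y)$, when
\[\lim_{R\to\infty}\frac1R\int_{R_0<r<R}\big|u-r^{-d/2}(e^{-i\lambda r}b_-+e^{i\lambda r}b_+)\big|^2dV_g=0.\]
For $\lambda>0$ and $b_-\in L^2(Y)$, exactly one solution of $(H-\lambda^2)u=0$ satisfies $u\sim(b_-,b_+)$ for some $b_+$. The scattering matrix is the unitary map $S(\lambda):b_-\mapsto b_+$. It plays the role of a Dirichlet-to-Neumann (DN) map at infinity. We ask whether it determines $(M,g,A,q)$.

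\subsection{Motivations}
A medium probed from far away need not be homogeneous outside a bounded set. In acoustics and optics, the inhomogeneity also affects the speed of propagation, so that the rays themselves are unknown. There is then no region where the equation is known and from which the measurements could be continued inwards.

\subsection{Known results}
Kian \cite{Ki} and Kian and Soussi \cite{KS} recover non-compactly supported electromagnetic potentials in a Euclidean waveguide from the DN map. The partial data results of \cite{KS} require the coefficients to be known near the boundary. For the Euclidean metric of $\R^n$, short range potentials are determined by high energy scattering data \cite{Fa,EW,Ni1}. One energy suffices for exponentially decaying potentials when $n\ge3$ \cite{No,ER,PSU}.

When the metric is unknown, the boundary control method \cite{BK,KOP} solves the problem on compact manifolds with boundary, hence for compactly supported perturbations. Uniqueness from the zero frequency DN map of a compact manifold has recently been announced \cite{OA}. Isozaki and Lassas \cite{IL} treat very general ends, assuming that the metric is known on one of them. See also \cite{Ni2} for semiclassical data and compactly supported perturbations.

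For asymptotically hyperbolic manifolds, S\'a Barreto \cite{SB1} proved that the scattering matrix at all energies determines the manifold, with no knowledge of the metric near infinity. The asymptotically Euclidean problem, which belongs to the program of \cite{Me2} and is the motivation of \cite{SB2}, has to our knowledge remained open. The method of \cite{SB1} needs a support theorem for radiation fields. Such a theorem is false for general finite energy data, even in $\R^n$, and is proved in \cite{SB2} for rapidly decaying data on warped product ends.

Several partial results are known. Asymptotic expansions at infinity are recovered, under various hypotheses, in \cite{JS,WY}. The linearized geometric problem, that is, the ray transform on asymptotically conic spaces, is studied in \cite{GLT} under global geometric assumptions, and in \cite{VZ,JV} near infinity under decay assumptions of Gaussian type.

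\subsection{Statement of the main results}
We call $(M_j,g_j,A_j,q_j)$, $j=1,2$, \emph{equivalent} if there are a diffeomorphism $\Phi:M_1\to M_2$ and a smooth function $\kappa:M_1\to\mathbb S^1$, tending to $1$ at infinity, such that
\[\Phi^*g_2=g_1,\qquad \Phi^*A_2=A_1-i\kappa^{-1}d\kappa,\qquad \Phi^*q_2=q_1.\]

\begin{theorem}\label{t1}
Let $n\ge3$ and let $(M_j,g_j,A_j,q_j)$, $j=1,2$, be short range. Assume that, for some $\lambda_0>0$,
\begin{equation}\label{S}
S_1(\lambda)=S_2(\lambda),\qquad\lambda\ge\lambda_0.
\end{equation}
Then the two quadruples are equivalent, with $\Phi(x)-x\to0$ as $|x|\to\infty$.
\end{theorem}

Let $\varphi_t$ be the geodesic flow on the unit sphere bundle $SY$. We introduce the condition
\begin{equation}\label{N}
\big(F\in C^\infty(SY),\ m\in\mathbb Z\setminus\{0\},\ F\circ\varphi_t=e^{imt}F\text{ for all }t\big)\ \Longrightarrow\ F=0.
\end{equation}
It holds if the flow is mixing, for instance in negative curvature. The flow has at most countably many eigenvalues on $L^2(SY)$. Hence, for \emph{every} metric $h$, the metric $c^2h$ satisfies \eqref{N} for all $c>0$ outside a countable set.

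\begin{theorem}\label{t2}
Let $n\ge3$ and let $(M_j,g_j,A_j,q_j)$, $j=1,2$, be of scattering type over $(Y,h)$. Assume either that \eqref{N} holds, or that $g_1-g_2$, $A_1-A_2$ and $q_1-q_2$ belong to $S^{-\infty}$. Then \eqref{S} implies that the two quadruples are equivalent, with $\Phi$ equal to the identity near infinity.
\end{theorem}

Both theorems rest on a result about geodesics. Consider on the end a metric
\begin{equation}\label{nf}
g=dr^2+r^2h_r,\qquad g-g_c\in S^{-\rho},\quad 0<\rho<1.
\end{equation}
Let $\mu$ be the momentum dual to $y$. For $z_-=(y_-,\mu_-)\in T^*Y$ with $|\mu_-|$ large, there is a unique unit speed geodesic coming from infinity with $(y,\mu)\to z_-$ as $t\to-\infty$ (see Section \ref{geo}). It stays in the end and returns to infinity, and $(y,\mu)$ has a limit $z_+$ as $t\to+\infty$. Its sojourn time is
\[T=\lim_{t\to+\infty}\big(2t-r(t)-r(-t)\big).\]
We call $z_-\mapsto(z_+,T)$ the \emph{lens data}.

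\begin{theorem}\label{t3}
Let $n\ge3$. Let $g_1,g_2$ satisfy \eqref{nf} and have the same lens data for all large $|\mu_-|$. Then $g_1=g_2$ for large $r$ in each of the following cases:
\begin{itemize}
\item[(a)] $Y$ is the unit sphere and $g_1-g_2\in S^{-m}$ for some $m>1$;
\item[(b)] both metrics are of scattering type and \eqref{N} holds;
\item[(c)] $g_1-g_2\in S^{-\infty}$.
\end{itemize}
\end{theorem}

Theorem \ref{t3} is an analogue at infinity of the local boundary rigidity theorem of Stefanov, Uhlmann and Vasy \cite{SUV2}, but the nonlinear part of the proof is different. Let $\eps(R)$ be the size of $g_1-g_2$ in $\{r\ge R\}$. We show that
\[\eps(R+\delta)\le C\delta^{-K}\eps(R)^{3/2},\]
and De Giorgi's iteration forces $\eps$ to vanish at a finite radius. This argument tolerates a loss of derivatives, of decay and of domain in the linear estimate. The use of a quadratic remainder together with interpolation comes from \cite{SU}. The linear estimate uses the artificial boundary of Uhlmann and Vasy \cite{UV} and the weighted solenoidal gauge of \cite{SUV1}. Here it has to be proved with a polynomial weight at infinity and in the presence of conjugate points.

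We do not treat $n=2$. When \eqref{N} fails, Theorem \ref{t2} does not say whether the Taylor series at infinity is determined.

\subsection{Outlines}
In Section 2 we construct Gaussian beams and extract the lens data from $S(\lambda)$. Theorem \ref{t3} is proved in Section 3, and Theorems \ref{t1} and \ref{t2} in Section 4. The appendix contains the proof of the weighted estimate for the ray transform.

\section{Gaussian beam solutions}
\subsection{The direct problem}
We first put both settings in a common form. In the short range case, take $\rho<1$. The Cartesian Christoffel symbols $\Gamma$ belong to $S^{-2-\rho}$. For $\theta\in\mathbb S^d$ and large $t$, the contraction principle solves
\[x(t,\theta)=t\theta-\int_t^\infty(s-t)\,\Gamma(x)(\dot x,\dot x)\,ds,\]
and differentiation of this equation gives $x-t\theta\in S^{-\rho}$. The curves $x(\cdot,\theta)$ are unit speed geodesics. The product $g(\dot x,\partial_\theta x)$ is constant in $t$ and is $O(t^{-\rho})$, so it vanishes. Thus $g=dr^2+r^2h_r$ in the coordinates $(r,y)=(t,\theta)$. This change of coordinates preserves the short range conditions and $S(\lambda)$.

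In both settings, adding to $A$ the differential of a function equal to $\int_r^\infty A(\partial_r)\,dr$ near infinity preserves the hypotheses and $S(\lambda)$. We call a symmetric tensor $f$ \emph{tangential} if $f(\partial_r,\cdot)=0$; functions are tangential by convention. From now on \eqref{nf} holds, $A,q\in S^{-1-\rho}$, and $A$ is tangential for large $r$.

Let $\mathcal U(\lambda)b_-$ be the solution which defines $S(\lambda)b_-$. We use the following standard facts of stationary scattering theory. See \cite{Me1,IS,IL}, and \cite[Chapters XIV and XXX]{Ho} or \cite[Section 2]{PSU} for the treatment of short range first order terms.
\begin{itemize}
\item[(F1)] (Rellich's theorem.) If $(H-\lambda^2)u=0$ in $\{r>R\}$ and $u\sim(0,0)$, then $u=0$ there.
\item[(F2)] (Limiting absorption.) For $F\in H^{-1}_{\rm comp}(M)$, the equation $(H-\lambda^2)v=F$ has a solution $v\in H^1_{\rm loc}$ with $v\sim(0,b_+)$ for some $b_+$.
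\item[(F3)] (Green's formula.) Let $(H-\lambda^2)v=F$ and $v\sim(b_-,b_+)$, where $r^sF\in L^2$ near infinity for some $s>1/2$. Then $\norm{\mathcal U(\lambda)^*F}=2\lambda\norm{b_+-S(\lambda)b_-}$.
\item[(F4)] (Stone's formula.) For $F\in L^2_{\rm comp}(M)$, we have $\int_0^\infty\norm{\mathcal U(\lambda)^*F}^2d\lambda\le2\pi\norm F^2$.
\end{itemize}

\subsection{Geodesics near infinity}\label{geo}
Write covectors as $\nu\,dr+\mu\,dy$, and put $z=(y,\mu)$ and $e(r,z)=|\mu|_{h_r}/r$. On the unit cosphere bundle, for $\mu\ne0$, we can write
\[\nu=-\cos\alpha,\qquad e(r,z)=\sin\alpha,\qquad0<\alpha<\pi.\]
Since $r\partial_r\log e=-1+O(r^{-\rho})$, the second equation defines $r=r(\alpha,z)$ for large $|\mu|$. Set $k(\alpha,z)=r(\alpha,z)\sin\alpha$. Then $k-|\mu|_h$ is a symbol of order $1-\rho$ in $z$, uniformly in $\alpha$, and it extends continuously to $\alpha\in[0,\pi]$. Moreover,
\begin{equation}\label{form}
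\nu\,dr+\mu\,dy=\mu\,dy-k\,d\alpha+d(\nu r).
\end{equation}
Hence the geodesics, parametrized by $\alpha$, are the Hamiltonian curves of $k(\alpha,\cdot)$ on $T^*Y$.

For large $|\mu_-|$, the curve with $z(0)=z_-$ exists on $[0,\pi]$, and $z_+=z(\pi)$. After division of $\mu$ by $|\mu_-|$, it is $O(|\mu_-|^{-\rho})$-close to a unit speed geodesic of $(Y,h)$. We call the corresponding geodesics $\gamma$ of $g$ \emph{exterior}. On $\gamma$, the function $r$ reaches its minimum $p=p(\gamma)$ at $\alpha=\pi/2$, at a point which we call the \emph{vertex}. Every geodesic tangent to $\{r=p\}$, with $p$ large, is exterior. We have
\begin{equation}\label{par}
p\simeq|\mu_-|,\qquad r\simeq\frac p{\sin\alpha},\qquad \dot\nu=-e\,\partial_re,\qquad dt=\big(1+O(r^{-\rho})\big)\frac{r\,d\alpha}{\sin\alpha}.
\end{equation}
Since $(1-|\nu|)r\to0$ at both ends, \eqref{form} gives
\begin{equation}\label{act}
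T=\int_0^\pi\big(\mu\,dy-k\,d\alpha\big).
\end{equation}

Let $f\in S^{-m}$ be a tangential symmetric tensor of order $\ell\in\{0,1,2\}$, with $m+\ell>1$. Its ray transform is
\[If(\gamma)=\int_\R f(\dot\gamma,\dots,\dot\gamma)\,dt.\]
In the variable $\alpha$, the integrand is $O(p^{1-m}\sin^{m+\ell-2}\alpha)$. Let $I_c$ be the ray transform of $g_c$. Comparing the geodesics of $g$ and $g_c$ which have the same $z_-$, we find
\begin{equation}\label{comp}
If-I_cf=O(p^{1-m-\rho}).
\end{equation}

\subsection{Principal parts of the beams}
Fix an exterior geodesic $\gamma$, and coordinates on $Y$ near $y_\pm$. With a cutoff $\chi$ equal to $1$ near $y_-$, put
\[b_-(\lambda,y)=\chi(y)\exp\big(i\lambda\mu_-\cdot(y-y_-)-\lambda|y-y_-|^2\big).\]

\begin{lemma}\label{beam}
For each $N$ there are smooth functions $v_\lambda\sim(b_-,b_+)$, $\lambda\ge1$, supported in the end, such that $F_\lambda=(H-\lambda^2)v_\lambda$ satisfies
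\begin{equation}\label{res}
|F_\lambda|+r^{-1}|\partial_\lambda F_\lambda|\le C\lambda^{-N}r^{-d/2-1-\rho}.
\end{equation}
Here $b_+=e^{i\lambda\psi}(c_0+\lambda^{-1}c_1+\cdots)$ is a finite sum supported near $y_+$, and
\[\psi(y_+)=T,\qquad d\psi(y_+)=\mu_+,\qquad \operatorname{Im}\psi\ge c|y-y_+|^2.\]
The phase $\psi$ depends only on $g$ near $\gamma$, and $c_0$ depends only on $g$ and $A$ near $\gamma$. We have $c_0(y_+)=c_\gamma e^{-iIA(\gamma)}$, where $c_\gamma\neq0$ depends only on $g$ near $\gamma$. Adding $q'$ to $q$ adds $-\frac i2c_0(y_+)Iq'(\gamma)$ to $c_1(y_+)$.
\end{lemma}

\begin{proof}
We use the Gaussian beam ansatz $e^{i\lambda\phi}\sum_j\lambda^{-j}a_j$, in which the eikonal and transport equations are solved to high order along $\gamma$. On bounded parts of $\gamma$ this is the classical construction \cite{Ra}. It remains to control the two ends.

After conjugation by the square root of the volume density, $H$ becomes $-\partial_r^2+r^{-2}L_r+\tilde q$. Here $\tilde q\in S^{-1-\rho}$, and $L_r$ is a second order operator on $Y$ with coefficients in $S^0$. Write $\phi=\pm r+\psi(r,y)$. We take $\psi$ and the $a_j$ polynomial in $y-y(r)$, and cut off the amplitudes near $y_\pm$. The equations are
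\begin{gather*}
(\pm1+\partial_r\psi)^2+r^{-2}h_r^{-1}(d_y\psi,d_y\psi)=1,\\
2i(\pm1+\partial_r\psi)\partial_ra_j+r^{-2}B_ra_j=(-\partial_r^2+r^{-2}L_r+\tilde q)a_{j-1},
\end{gather*}
where $a_{-1}=0$ and $B_r$ is of first order in $y$, with coefficients in $S^0$.

The graph of $\partial_y^2\psi$ along $\gamma$ is transported by the linearized flow of $k$. This flow is real, symplectic and defined on all of $[0,\pi]$. So the Hessian can be prescribed at the incoming end, and at the outgoing end it has a limit with positive definite imaginary part. The higher Taylor coefficients of $\psi$ solve, successively, linear equations in $r$ with coefficients and sources in $S^{-2}$. Those of the $a_j$ solve such equations with $S^{-1-\rho}$ in place of $S^{-2}$. They too can be prescribed at the incoming end, so as to produce $b_-$, and they converge at the outgoing end.

The errors in the equations are $O(r^{-1-\rho}|y-y(r)|^{N'})$ with $N'$ arbitrary, which gives \eqref{res}. Along $\gamma$ we have $\dot\phi=1$, whence $\psi(y_+)=T$. The last assertions follow by integrating the first two transport equations along $\gamma$.
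\end{proof}

\subsection{Remainder term of the beams}
Because of trapping, the resolvent need not be polynomially bounded in $\lambda$. We therefore average over the energy.

\begin{lemma}\label{rem}
We have $\int_\Lambda^{\Lambda+1}\norm{S(\lambda)b_--b_+}^2d\lambda=O(\Lambda^{-2N})$ as $\Lambda\to\infty$.
\end{lemma}

\begin{proof}
Let $\zeta\in C_0^\infty(\R)$ equal $1$ on $[0,1]$, and put $G_j(\lambda)=\zeta(\lambda-\Lambda)\mathbf 1_{\{2^j\le r<2^{j+1}\}}F_\lambda$. Let $\widehat G_j$ be its Fourier transform in $\lambda$. By Plancherel's formula and \eqref{res},
\[\int\norm{\widehat G_j(s)}_{L^2(M)}ds\le C\norm{G_j}_{L^2(\R\times M)}^{1/2}\norm{\partial_\lambda G_j}_{L^2(\R\times M)}^{1/2}\le C\Lambda^{-N}2^{-j\rho}.\]
Fourier inversion, Minkowski's inequality and (F4) give the same bound for the $L^2(d\lambda)$ norm of $\mathcal U(\lambda)^*G_j(\lambda)$. We sum over $j$ and apply (F3).
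\end{proof}

Assume now \eqref{S}. Fix $z_-$ with $|\mu_-|$ large, and construct the beams of $H_1$ and $H_2$ with the same $b_-$ and with $N=d+2$. Lemma \ref{rem} yields
\begin{equation}\label{bb}
\int_\Lambda^{\Lambda+1}\norm{b_+^{(1)}-b_+^{(2)}}^2d\lambda=O(\Lambda^{-2d-4}).
\end{equation}

\begin{proposition}\label{lens}
Under \eqref{S}, the metrics $g_1$ and $g_2$ have the same lens data for large $|\mu_-|$, and $c_0^{(1)}(y_+)=c_0^{(2)}(y_+)$.
\end{proposition}

\begin{proof}
We have $\norm{b_+^{(j)}}^2\simeq\lambda^{-d/2}$. If $z_+^{(1)}\ne z_+^{(2)}$, the scalar product of the two profiles is $O(\lambda^{-\infty})$, which contradicts \eqref{bb}. Thus they have the same $z_+$. Set $y=y_++\lambda^{-1/2}y'$ and divide $b_+^{(j)}$ by $\exp(i\lambda T_j+i\lambda^{1/2}\mu_+\cdot y')$. The result converges in $L^2(dy')$ to a Gaussian $\Theta_j$ with $\Theta_j(0)=c_0^{(j)}(y_+)$. By \eqref{bb},
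\[\int_\Lambda^{\Lambda+1}\norm{e^{i\lambda(T_1-T_2)}\Theta_1-\Theta_2}^2d\lambda\longrightarrow0.\]
This forces $T_1=T_2$ and $\Theta_1=\Theta_2$.
\end{proof}

\section{Rigidity results near infinity}
In this section $I$ is the ray transform of $g_1$, and $|f|_1=|f|+r|\nabla f|$, computed with $g_c$.

\subsection{Linearization of the lens data}
\begin{lemma}\label{quad}
Let $g_1,g_2$ satisfy \eqref{nf} and have the same lens data for large $|\mu_-|$. Then the tangential tensor $f=g_2-g_1$ satisfies, for all exterior geodesics $\gamma$ of $g_1$ with $p$ large,
\begin{equation}\label{Q}
|If(\gamma)|\le Cp\,\sup_\gamma|f|_1^2.
\end{equation}
\end{lemma}

\begin{proof}
Put $\eps=\sup_\gamma|f|_1$. Let $z_1(\alpha)$ represent $\gamma$, and let $z_2(\alpha)$ represent the geodesic of $g_2$ with the same $z_-$. We measure distances in $T^*Y$ after dividing $\mu$ by $p$.

Let $r_j=r_j(\alpha,z_1(\alpha))$ be the solution of $e_j=\sin\alpha$. At $(r_1,z_1)$, the function $\log(e_2/e_1)$ and its first derivatives in $(\log r,z)$ are $O(\eps)$. By the implicit function theorem, $r_2/r_1=1+O(\eps)$, and the Hamiltonian fields of $k_1$ and $k_2$ differ by $O(\eps)$ along $z_1$. By Gronwall's lemma, $z_1$ and $z_2$ are $O(\eps)$-close in $C^1([0,\pi])$.

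Let $\mathcal A_j$ be the action \eqref{act} associated with $k_j$. The two curves have the same endpoints, and $z_2$ is critical for $\mathcal A_2$. Hence $\mathcal A_2(z_2)=\mathcal A_2(z_1)+O(p\eps^2)$, and
\begin{equation}\label{dT}
0=T_2-T_1=-\int_0^\pi(r_2-r_1)\sin\alpha\,d\alpha+O(p\eps^2).
\end{equation}
At $(r_1,z_1)$ we have $e_2^2=\sin^2\alpha-f(\dot\gamma,\dot\gamma)+O(\eps^2\sin^2\alpha)$. Between $r_1$ and $r_2$ we have $\partial_re_2^2=-2\dot\nu(1+O(\eps))$, with $\dot\nu$ computed on $\gamma$. Therefore
\[r_2-r_1=-\frac{f(\dot\gamma,\dot\gamma)}{2\dot\nu}+O(r_1\eps^2).\]
Since $\sin\alpha\,d\alpha=\dot\nu\,dt$ and $r_1\sin\alpha\simeq p$, the right hand side of \eqref{dT} equals $\frac12If(\gamma)+O(p\eps^2)$.
\end{proof}

\subsection{Recovery of the asymptotics}
The next lemma adapts ideas used for asymptotic expansions in \cite{JS,WY,GLT}. In its first case no expansion is assumed.

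\begin{lemma}\label{asym}
Let $f$ be a tangential symmetric tensor of order $\ell\le2$ which satisfies \eqref{Q} for large $p$. Then $f\in S^{-\infty}$ in each of the following cases:
\begin{itemize}
\item[(a)] $Y$ is the unit sphere and $f\in S^{-m}$ for some $m>1$;
\item[(b)] \eqref{N} holds, the components of $f$ are smooth in $(1/r,y)$, and $f\in S^{-1}$ if $\ell=2$, $f\in S^{-2}$ if $\ell<2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) It suffices to show that $f\in S^{-m-\rho/4}$ and to repeat the argument. By \eqref{Q} and \eqref{comp}, $I_cf=O(p^{1-m-\rho})$ on lines at distance $p$ from the origin. The derivatives of order $j$ of $I_cf$ under translations of the line are $O(p^{1-m-j})$. By interpolation, they are $O(p^{1-m-j-\rho/2})$.

Let $|x|=r$ be large, and let $\Pi$ be a $2$-plane through $x$ at distance greater than $r/2$ from the origin. In orthonormal coordinates on $\Pi$ define, for $\ell=0,1,2$ respectively,
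\[W_\Pi=f,\qquad W_\Pi=\partial_2f_1-\partial_1f_2,\qquad W_\Pi=\partial_2^2f_{11}-2\partial_1\partial_2f_{12}+\partial_1^2f_{22}.\]
Parametrize the lines of $\Pi$ by their direction $\theta$ and their signed distance $s$ to $x$. For these lines $p\simeq r+|s|$, and the Radon transform of $W_\Pi$ is $\pm\partial_s^\ell I_cf$. Since $m>1$, Radon's inversion formula applies and gives
\[|W_\Pi(x)|\le C\int_{\mathbb S^1}\Big|\,\mathrm{p.v.}\!\int_\R\partial_s^{\ell+1}I_cf(\theta,s)\frac{ds}s\Big|\,d\theta\le Cr^{-m-\ell-\rho/2}.\]
As $n\ge3$, the admissible planes form a nonempty open subset of the Grassmannian, which is independent of $x$ up to rotation. A $2$-form is determined by its values on such a set of planes, and an algebraic curvature tensor by its sectional curvatures there. So the same bound holds for $f$ if $\ell=0$, for $df$ if $\ell=1$, and for the linearized curvature tensor of $f$ if $\ell=2$.

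Let $\tilde f$ denote the components of $f$ in the coframe $r\,dy$. For $\ell=1,2$, the components of $df$, respectively of the linearized curvature, with $\ell$ radial indices are constant multiples of $r^{-1}\partial_r^\ell(r\tilde f)$. Since $r\tilde f\in S^{1-m}$ and $m>1$, integration from infinity gives $\tilde f=O(r^{-m-\rho/2})$. By interpolation, $f\in S^{-m-\rho/4}$.

(b) Suppose that $f\in S^{-m}$ with $m$ an integer. Regard the coefficient of $r^{-m}$ as a function $F$ on $SY$, and put $j=m+\ell-2\ge0$. Let
\[E_j=\int_0^\pi\sin^j\alpha\;F\circ\varphi_\alpha\,d\alpha.\]
By \eqref{par} and \eqref{comp}, $|\mu_-|^{m-1}If\to E_j$ as $|\mu_-|\to\infty$. So $E_j=0$ by \eqref{Q}.

Let $Z$ generate $\varphi_t$. For $j\ge2$, integration by parts gives $(Z^2+j^2)E_j=j(j-1)E_{j-2}$. Thus $E_0=0$ or $E_1=0$. Now
\[ZE_0=F\circ\varphi_\pi-F,\qquad(Z^2+1)E_1=F\circ\varphi_\pi+F.\]
In both cases $t\mapsto F\circ\varphi_t$ is $2\pi$-periodic with mean zero. Its other Fourier coefficients vanish by \eqref{N}. Hence $F=0$ and $f\in S^{-m-1}$. We conclude by induction.
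\end{proof}

\subsection{Recovery of the metric}
Denote by $\norm f_{s,R'}$ the $H^s((1,2)\times Y)$ norm of the components of $f$, as functions of $(r/R',y)$. The following estimate is proved in the appendix.

\begin{proposition}\label{lin}
Let $n\ge3$ and let $g$ satisfy \eqref{nf}. There exist $R_1,K,C$ such that, for every tangential symmetric tensor $f\in S^{-\infty}$ of order $\ell\le2$,
\[\sup_{R'\ge R+\delta}\norm f_{-K,R'}\le C\delta^{-K}\sup_{p(\gamma)>R}p(\gamma)^K|If(\gamma)|,\qquad R\ge R_1,\quad0<\delta\le1.\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t3}]
By Lemmas \ref{quad} and \ref{asym}, the tensor $f=g_2-g_1$ belongs to $S^{-\infty}$ in all three cases. Put $\eps(R)=\sup_{r\ge R}|f|_1$. The constants below may depend on $f$, but not on $R$ or $\delta$.

The function $p^{K+1}\eps(p)^{1/4}$ is bounded. So, for large $R$ and $p(\gamma)>R$, \eqref{Q} gives
\[p^K|If(\gamma)|\le Cp^{K+1}\eps(p)^2\le C\eps(R)^{7/4}.\]
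For $K'$ large, Sobolev embedding and interpolation on $(1,2)\times Y$ give
\[\sup_{R'<r<2R'}|f|_1\le C\norm f_{-K,R'}^{6/7}\norm f_{K',R'}^{1/7},\]
and the last factor is bounded uniformly in $R'$. Proposition \ref{lin} now yields
\[\eps(R+\delta)\le C_1\delta^{-K}\eps(R)^{3/2},\qquad 0<\delta\le1,\]
for all large $R$.

Choose $R$ so large that $C_1\eps(R)^{1/2}\le4^{-K}$, and put $\eps_j=\eps(R+2-2^{1-j})$. Then $\eps_{j+1}\le C_12^{Kj}\eps_j^{3/2}$, and by induction $\eps_j\le4^{-Kj}\eps_0$. Letting $j\to\infty$, we obtain $\eps(R+2)=0$.
\end{proof}

\section{Uniqueness results on the whole manifold}
We prove Theorems \ref{t1} and \ref{t2} together. By Proposition \ref{lens} and Theorem \ref{t3}, $g_1=g_2$ for large $r$. In particular, the two metrics have the same exterior geodesics with large $p$.

\subsection{Recovery of the magnetic potential near infinity}
By Lemma \ref{beam} and Proposition \ref{lens}, $I(A_1-A_2)(\gamma)\in2\pi\mathbb Z$. This integral is $O(p^{-\rho})$, so it vanishes for large $p$. Then $A_1-A_2\in S^{-\infty}$, by hypothesis or by Lemma \ref{asym}. Proposition \ref{lin} gives $A_1=A_2$ for large $r$.

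\subsection{Recovery of the electric potential near infinity}
For large $p$, the two beams now have the same $\psi$ and the same $c_0$. By Lemma \ref{beam},
\[\norm{b_+^{(1)}-b_+^{(2)}}=\lambda^{-1-d/4}\big(c\,|I(q_1-q_2)(\gamma)|+o(1)\big),\qquad c>0.\]
So \eqref{bb} implies $I(q_1-q_2)(\gamma)=0$. As above, $q_1=q_2$ for large $r$.

\subsection{Recovery of the interior}
This last step follows the known reduction to a boundary problem, see \cite{IL}. Choose $R$ such that $H_1=H_2$ in $\{r>R-1\}$. Put $\Sigma=\{r=R\}$ and $M_j'=M_j\setminus\{r>R\}$. Let $\lambda\ge\lambda_0$ be such that $\lambda^2$ is not a Dirichlet eigenvalue on $M_1'$ or $M_2'$. By \eqref{S} and (F1), $\mathcal U_1(\lambda)b=\mathcal U_2(\lambda)b$ in $\{r>R-1\}$ for all $b\in L^2(Y)$.

The traces of these solutions are dense in $L^2(\Sigma)$. Indeed, let $\phi$ be orthogonal to them, and apply (F2) to $F=\phi\,\delta_\Sigma$. By (F3) and (F1), the solution $v$ vanishes for $r>R$. It then solves the homogeneous Dirichlet problem in $M'_j$. Hence $v=0$ and $\phi=0$.

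It follows that the DN maps of $H_j-\lambda^2$ on $M_j'$ coincide. They are meromorphic in $\lambda^2$, so they coincide at all complex energies. By Laplace transformation, the DN maps of $\partial_t^2+H_j$ coincide for all times.

We now apply \cite[Theorem 1.1]{KOP} to the trivial line bundle. This theorem states that the hyperbolic DN map of a connection Laplacian with a symmetric potential determines the compact connected manifold, the metric, the Hermitian connection and the potential, up to a unitary bundle isomorphism which covers an isometry and is the identity over the boundary. We obtain $\Phi$ and $\kappa$ on $M_1'$.

The metrics agree near $\Sigma$ and $\Phi$ preserves normal geodesics, so $\Phi$ is the identity near $\Sigma$. Since $A_1=A_2$ there, $\kappa=1$ near $\Sigma$. We extend $\Phi$ by the identity and $\kappa$ by $1$. Undoing the normalizations of Section 2.1 completes the proof of Theorems \ref{t1} and \ref{t2}.\qed

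\appendix
\section{A weighted estimate for the ray transform}
We prove Proposition \ref{lin}. We use two classical facts about ray transforms with smooth compactly supported weights, along the geodesics of a smooth connection (see \cite{FSU,SU}).
\begin{itemize}
\item[(R1)] If there are no conjugate points on the arcs involved, the normal operator is a classical pseudodifferential operator of order $-1$, which depends continuously on the connection and the weights. As a quadratic form on tensors $F$, its principal symbol at $(x,\xi)$ is an integral of $|F(v,\dots,v)|^2$ over the directions $v\in\ker\xi$. The density is nonnegative, and positive where the weight does not vanish.
\item[(R2)] The transform is bounded from $H^{-1/2}_{\rm comp}$ to $L^2$, uniformly for bounded families of connections and weights. This follows from (R1) by cutting the geodesics into short arcs, so conjugate points are allowed.
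\end{itemize}

\subsection{Scaling}
For large $R$ and $\tau$, define on $\Omega=\{r>R\}$
\[w=(r-R)^\tau,\qquad a=\frac{r-R}\tau,\qquad\beta=\Big(\frac ar\Big)^{1/2}\le\tau^{-1/2},\qquad G=\frac{dr^2}{a^2}+\frac{h_r}{\beta^2}.\]
To $P=(r_P,y_P)\in\Omega$ we attach the chart $x=(x_0,x')\in\R\times\R^d$ given by
\[r=r_P+a_Px_0,\qquad y=\exp_{y_P}(\beta_Px'),\]
where $\exp$ refers to $h_{r_P}$. Let $B_s$ be the ball $\{|x|<s\}$. In this chart,
\[a/a_P=1+x_0/\tau,\qquad r/r_P=1+\beta_P^2x_0,\qquad w/w_P=(1+x_0/\tau)^\tau.\]
The radial geodesic equation of $g$ is $\ddot r=(1+O(r^{-\rho}))\,r\,h_r(\dot y,\dot y)$. Hence, as $\tau,R\to\infty$, the charts exhaust $\R^n$ and the following limits hold in $C^\infty_{\rm loc}$, uniformly in $P$. We have $G\to dx^2$ and $w/w_P\to e^{x_0}$, and the Christoffel symbols of $g$ tend to those of the system
\begin{equation}\label{model}
\ddot x_0=|\dot x'|^2,\qquad\ddot x'=0.
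\end{equation}
This system has no conjugate points, since the coordinates $(x_0-|x'|^2/2,x')$ straighten its solutions.

We label a geodesic with $p>R$ by its vertex and its direction $\omega\in\mathbb S^{d-1}$ there. We use the parameter $s=t/(p\beta(p))$, with $s=0$ at the vertex, so that the geodesic has unit $G$-speed at that point. For symmetric tensors $u$ and $v$ of orders $\ell$ and $\ell-1$, put
\begin{gather*}
Ju(\gamma)=\int\frac{w(p)}{w}\,u\Big(\frac{d\gamma}{ds},\dots,\frac{d\gamma}{ds}\Big)ds=(p\beta(p))^{\ell-1}w(p)\,I(u/w)(\gamma),\\
Dv=w\nabla^{\rm sym}(v/w).
\end{gather*}
Here $\nabla^{\rm sym}$ is the symmetrized covariant derivative of $g$, and $D=0$ if $\ell=0$. We have $JDv=0$ for $v\in C_0^\infty(\Omega)$. Let $D^*$ be the formal adjoint of $D$ with respect to $G$.

In the limit, $D$ becomes an operator $D_0$ with constant coefficients, and $J$ becomes
\[J_0u(x,\omega)=\int_\R e^{-s^2/2}\,u_{x+(s^2/2,s\omega)}\big((s,\omega),\dots,(s,\omega)\big)\,ds.\]

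Fix a radial $\chi_0\in C_0^\infty(B_2)$ equal to $1$ on $B_1$. Put
\[\norm u_*=\sup_{P\in\Omega}\norm{\chi_0u}_{H^{-1/2}(\R^n)},\]
where $u$ is written in the chart at $P$. Then $\norm u_*\le C\norm u_{L^2(G)}$. Let $\mathcal G_P$ be the set of geodesics whose vertex lies in the ball $B_{20}$ of this chart, with the measure $dx\,d\omega$.

\subsection{The distant part of the geodesics}
Let $\vartheta\in C^\infty(\R)$ equal $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. For $P\in\Omega$ and $N\ge1$, put $\vartheta_N=\vartheta(x_0/N)$. This is a function of $r$, defined on all of $\Omega$.

\begin{lemma}\label{tail}
For all large $\tau$ and $R$, and with $C$ independent of $\tau,R,P,N$, we have
\[\norm{Ju}_{L^2(\mathcal G_P)}\le C\norm u_*,\qquad\norm{J((1-\vartheta_N)u)}_{L^2(\mathcal G_P)}\le CN^{-1}\norm u_*.\]
\end{lemma}

\begin{proof}
The term $J(\vartheta_1u)$ is bounded by (R2). Put $u_N=(\vartheta_{2N}-\vartheta_N)u$, which is supported in $\{N\le x_0\le4N\}$. We claim that
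\begin{equation}\label{dy}
\norm{Ju_N}_{L^2(\mathcal G_P)}\le CN^{K_0}(1+N/\tau)^{-\tau}\norm u_*,
\end{equation}
with $K_0$ depending only on $n$. For $\gamma\in\mathcal G_P$ we have $w(p)\le Cw_P$. On the support of $u_N$, the function $w_P/w$ and its $G$-derivatives are $O((1+N/\tau)^{-\tau})$. This accounts for the factor involving $\tau$. For the rest, fix a small $c>0$ and distinguish two cases.

Suppose that $N\beta_P^2\le c$. The arcs of the geodesics of $\mathcal G_P$ on which $x_0\le4N$ lie in $\{|x'|\le C\sqrt N\}$. Use the coordinates $(x_0/N,x'/\sqrt N)$ and the parameter $s/\sqrt N$. This amounts to replacing $\beta_P$ by $\sqrt N\beta_P\le\sqrt c$ and $a_P$ by $Na_P$. So the Christoffel symbols remain bounded in $C^\infty$, and the arcs have bounded length and speed comparable to $1$. Thus (R2) applies uniformly. On the support of $u_N$ we have $a_P\le a\le CNa_P$, so $G$ is comparable to the Euclidean metric of the new coordinates, up to powers of $N$.

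Suppose that $N\beta_P^2>c$. On the support of $u_N$ we have $r\simeq r_N:=r_P+Na_P$. We apply (R2) to the metrics $g/r_N^2$ on the annulus $\{r\simeq r_N\}$. After rescaling $r$, these metrics form a bounded family on a fixed compact manifold, and geodesics cross it in bounded time. In this case $\beta_P^{-2}\le N/c$ and $r_N/r_P\le1+N$. Consequently $g/r^2\le G\le CN^2g/r^2$ on the support of $u_N$. The Liouville measure of $g/r_N^2$ on $\mathcal G_P$ is comparable to $(r_P/r_N)^{2d}\beta_P^{d+2}\,dx\,d\omega$.

In both cases, the relevant region is covered by at most $CN^C$ unit $G$-balls. The changes of tensor components, of parameter, of measure and of $H^{-1/2}$ norm each cost at most $CN^C$; for the last one, interpolate between $L^2$ and $H^{-1}$. This proves \eqref{dy}.

Finally, $(1+N/\tau)^{-\tau}$ decreases with $\tau$. For $\tau\ge K_0+1$, the right hand side of \eqref{dy} is therefore at most $CN^{-1}\norm u_*$. We conclude by a dyadic summation.
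\end{proof}

\subsection{The estimate for solenoidal tensors}
\begin{lemma}\label{sol}
There exist $\tau_0,R_1,C$ such that, for $\tau\ge\tau_0$ and $R\ge R_1$, every $u\in L^2(G)$ with $D^*u=0$ satisfies $\norm u_*\le C\norm{Ju}_{L^\infty}$.
\end{lemma}

\begin{proof}
Otherwise there are $\tau_j,R_j\to\infty$ and tensors $u_j$ with
\[D_j^*u_j=0,\qquad\norm{u_j}_*=1,\qquad\norm{J_ju_j}_{L^\infty}\to0.\]
We work in charts in which $\norm{\chi_0u_j}_{H^{-1/2}}\ge1/2$. Along a subsequence, $u_j\rightharpoonup u$ in $H^{-1/2}_{\rm loc}(\R^n)$. The limit has uniformly bounded $H^{-1/2}$ norms on unit balls, so it is tempered.

\emph{Step 1: $u=0$.} Clearly $D_0^*u=0$. For fixed $N$, $J_j(\vartheta_Nu_j)$ converges to $J_0(\vartheta_Nu)$ in the sense of distributions. By Lemma \ref{tail}, applied in finitely many charts, the remaining terms are $O(1/N)$ on any bounded set of geodesics. Hence $J_0u=0$.

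For each $\omega$, the operator $J_0(\cdot,\omega)$ is convolution with a rapidly decreasing measure, so it is a smooth Fourier multiplier. Fix a frequency $(\xi_0,\xi')$ and put $\sigma=1-i\xi_0\neq0$. In the symbol $\widehat D_0$, differentiation in $x_0$ acts as multiplication by $-\sigma$. Solving a triangular system, we can write any tensor as $F=\widehat D_0v+F'$, where $F'$ has no $dx_0$ component. Since $\widehat J_0\widehat D_0=0$, a Gaussian integration gives
\[\widehat J_0F(\omega)=(2\pi/\sigma)^{1/2}e^{-(\omega\cdot\xi')^2/(2\sigma)}F'(\omega,\dots,\omega).\]
If this vanishes for all $\omega$, then $F=\widehat D_0v$. If moreover $\widehat D_0^*F=0$, then $F=0$. So $\widehat D_0^*$ and finitely many of the multipliers $\widehat J_0(\omega)$ form a smooth injective matrix near $(\xi_0,\xi')$, which annihilates $\hat u$. Therefore $u=0$.

\emph{Step 2: strong convergence.} Choose $\chi_1,\chi_2\in C_0^\infty(B_4)$, with $\chi_i=1$ near the support of $\chi_{i-1}$. Let $\theta\in C_0^\infty(B_{20})$ be a nonnegative function of the vertex, equal to $1$ on $B_{10}$. Put $Q_j=\chi_1J_j^*\theta^2J_j$, the adjoint being taken for the measures $dx$ and $dx\,d\omega$. By Lemma \ref{tail} and the dual of (R2),
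\[\limsup_{j\to\infty}\norm{Q_j(\vartheta_Nu_j)}_{H^{1/2}}\le C/N,\]
with $C$ independent of $N\ge4$.

For fixed $N$ and large $j$, there are no conjugate points on the arcs involved, because \eqref{model} has none. By (R1), the operators $Q_j(\vartheta_N-\chi_2)$ have smooth kernels, which converge and are supported in a fixed compact set. Since $u_j\rightharpoonup0$, these terms tend to zero. Letting then $N\to\infty$, we find
\[\norm{Q_j(\chi_2u_j)}_{H^{1/2}}\longrightarrow0.\]

The limit system $(Q_0\chi_2,D_0^*)$ has injective principal symbol near the support of $\chi_0$. Indeed, every parabola through a point of $B_4$ with direction in the cone $\{|v_0|<|v'|\}$ has its vertex in $B_{10}$. Because $n\ge3$, this cone meets every hyperplane $\ker\xi$ in a nonempty relatively open set. By (R1), a tensor $F$ in the kernel of the symbol of $Q_0$ vanishes on $\ker\xi$. So it is the symmetric product of $\xi$ and another tensor, or is zero if $\ell=0$. If also $F(\xi,\cdot)=0$, then $F=0$.

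The elliptic estimate, which is uniform for large $j$, now gives
\[\norm{\chi_0u_j}_{H^{-1/2}}\le C\big(\norm{Q_j(\chi_2u_j)}_{H^{1/2}}+\norm{\chi_2u_j}_{H^{-3/2}}\big)\longrightarrow0.\]
This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{lin}}
For a tensor $F$ of order $\ell$ which decays fast enough, let $v$ be the tensor, obtained by integration from $r=\infty$, for which $\mathcal NF:=F-\nabla^{\rm sym}v$ is tangential. Explicitly, $\mathcal NF=F$ if $\ell=0$, $\partial_rv=F_r$ if $\ell=1$, and
\[\partial_rv_r=F_{rr},\qquad\partial_r(g^{ab}v_b)=g^{ab}(2F_{rb}-\partial_bv_r)\qquad\text{if }\ell=2,\]
where $a,b$ here are indices on $Y$. The operator $\mathcal N$ fixes tangential tensors and annihilates $\nabla^{\rm sym}C_0^\infty$.

Let $\phi$ be a test tensor supported in $\{R'<r<2R'\}$. The transpose $\mathcal N^t$ involves only tangential derivatives and integrations in the outward direction. Hence $\mathcal N^t\phi$ is smooth and supported in $\{r>R'\}$. Together with its first derivatives, it is bounded by $Cr^{K_1}\norm\phi_{C^3}$. Here $K_1$ depends only on $n$, and the norm is taken in the variables $(r/R',y)$.

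Fix $\tau\ge\tau_0$, large compared with $K_1$ and $n$. Since $f\in S^{-\infty}$, we have $wf\in L^2(G)$. Write $wf=u+u'$, where $u'$ is the orthogonal projection of $wf$ onto the closure of $DC_0^\infty(\Omega)$. Then $D^*u=0$, and $Ju'=0$ by Lemma \ref{tail}. Lemma \ref{sol} gives
\begin{equation}\label{us}
\norm u_*\le C\norm{J(wf)}_{L^\infty}\le C\sup_{p>R}p^{\tau+1}|If|.
\end{equation}

Let $R'\ge R+\delta$. On $\{r>R'\}$ we have
\[w^{-1}\le(2R/\delta)^\tau r^{-\tau},\qquad g/r^2\le G\le C(R/\delta)^2g/r^2.\]
So $F\mapsto\langle F/w,\mathcal N^t\phi\rangle$ is continuous on $L^2(G)$, and it vanishes on $u'$. Summing over unit $G$-balls, we obtain
\[|\langle f,\phi\rangle|=|\langle f,\mathcal N^t\phi\rangle|=|\langle u/w,\mathcal N^t\phi\rangle|\le C(R/\delta)^{K_2}\norm u_*\norm\phi_{C^3},\]
with $C$ and $K_2$ independent of $R$, $R'$ and $\delta$. We insert \eqref{us}, use $R<p$, and bound $\norm\phi_{C^3}$ by $\norm\phi_{H^K}$ for $K$ large. The proposition follows by duality.\qed

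\begin{thebibliography}{SUV2}
\bibitem[BK]{BK} M. Belishev, Y. Kurylev, \emph{To the reconstruction of a Riemannian manifold via its spectral data (BC-method)}, Comm. PDE \textbf{17} (1992).
\bibitem[EW]{EW} V. Enss, R. Weder, \emph{The geometrical approach to multidimensional inverse scattering}, J. Math. Phys. \textbf{36} (1995).
\bibitem[ER]{ER} G. Eskin, J. Ralston, \emph{Inverse scattering problem for the Schr\"odinger equation with magnetic potential at a fixed energy}, Comm. Math. Phys. \textbf{173} (1995).
\bibitem[Fa]{Fa} L. Faddeev, \emph{Uniqueness of solution of the inverse scattering problem}, Vestnik Leningrad. Univ. \textbf{11} (1956).
\bibitem[FSU]{FSU} B. Frigyik, P. Stefanov, G. Uhlmann, \emph{The X-ray transform for a generic family of curves and weights}, J. Geom. Anal. \textbf{18} (2008).
\bibitem[GLT]{GLT} C. Guillarmou, M. Lassas, L. Tzou, \emph{X-ray transform in asymptotically conic spaces}, IMRN (2022).
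\bibitem[Ho]{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators}, Vols. II--IV, Springer.
\bibitem[IL]{IL} H. Isozaki, M. Lassas, \emph{Inverse scattering on non-compact manifolds with general metric}, arXiv preprint (2020).
\bibitem[IS]{IS} K. Ito, E. Skibsted, \emph{Stationary scattering theory on manifolds}, Ann. Inst. Fourier \textbf{71} (2021).
\bibitem[JV]{JV} Q. Jia, A. Vasy, \emph{The tensorial X-ray transform on asymptotically conic spaces}, Inverse Probl. Imaging \textbf{18} (2024).
\bibitem[JS]{JS} M. Joshi, A. S\'a Barreto, \emph{Recovering asymptotics of metrics from fixed energy scattering data}, Invent. Math. \textbf{137} (1999).
\bibitem[Ki]{Ki} Y. Kian, \emph{Determination of non-compactly supported electromagnetic potentials in an unbounded closed waveguide}, Rev. Mat. Iberoam. \textbf{36} (2020).
\bibitem[KS]{KS} Y. Kian, Y. Soussi, \emph{Stable recovery of non-compactly supported electromagnetic potentials in unbounded domain}, arXiv:2103.10092.
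\bibitem[KOP]{KOP} Y. Kurylev, L. Oksanen, G. Paternain, \emph{Inverse problems for the connection Laplacian}, J. Differential Geom. \textbf{110} (2018).
\bibitem[Me1]{Me1} R. Melrose, \emph{Spectral and scattering theory for the Laplacian on asymptotically Euclidian spaces}, in Spectral and scattering theory, Dekker, 1994.
\bibitem[Me2]{Me2} R. Melrose, \emph{Geometric scattering theory}, Cambridge University Press, 1995.
\bibitem[Ni1]{Ni1} F. Nicoleau, \emph{A stationary approach to inverse scattering for Schr\"odinger operators with first order perturbation}, Comm. PDE \textbf{22} (1997).
\bibitem[Ni2]{Ni2} F. Nicoleau, \emph{Inverse semiclassical scattering at fixed energy}, arXiv:2609.02175.
\bibitem[No]{No} R. Novikov, \emph{The inverse scattering problem at fixed energy for the three-dimensional Schr\"odinger equation with an exponentially decreasing potential}, Comm. Math. Phys. \textbf{161} (1994).
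\bibitem[OA]{OA} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint (2026), github.com/openai/math.
\bibitem[PSU]{PSU} L. P\"aiv\"arinta, M. Salo, G. Uhlmann, \emph{Inverse scattering for the magnetic Schr\"odinger operator}, J. Funct. Anal. \textbf{259} (2010).
\bibitem[Ra]{Ra} J. Ralston, \emph{Gaussian beams and the propagation of singularities}, MAA Stud. Math. \textbf{23} (1982).
\bibitem[SB1]{SB1} A. S\'a Barreto, \emph{Radiation fields, scattering, and inverse scattering on asymptotically hyperbolic manifolds}, Duke Math. J. \textbf{129} (2005).
\bibitem[SB2]{SB2} A. S\'a Barreto, \emph{A support theorem for the radiation fields on asymptotically Euclidean manifolds}, Math. Res. Lett. \textbf{15} (2008).
\bibitem[SU]{SU} P. Stefanov, G. Uhlmann, \emph{Stability estimates for the X-ray transform of tensor fields and boundary rigidity}, Duke Math. J. \textbf{123} (2004).
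\bibitem[SUV1]{SUV1} P. Stefanov, G. Uhlmann, A. Vasy, \emph{Inverting the local geodesic X-ray transform on tensors}, J. Anal. Math. \textbf{136} (2018).
\bibitem[SUV2]{SUV2} P. Stefanov, G. Uhlmann, A. Vasy, \emph{Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge}, Ann. of Math. \textbf{194} (2021).
\bibitem[UV]{UV} G. Uhlmann, A. Vasy, \emph{The inverse problem for the local geodesic ray transform}, Invent. Math. \textbf{205} (2016).
\bibitem[VZ]{VZ} A. Vasy, E. Zachos, \emph{The X-ray transform on asymptotically conic spaces}, Pure Appl. Anal. \textbf{6} (2024).
\bibitem[WY]{WY} R. Weder, D. Yafaev, \emph{On inverse scattering at a fixed energy for potentials with a regular behaviour at infinity}, Inverse Problems \textbf{21} (2005).
\end{thebibliography}
\end{document}
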